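\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\cost}{cost}

\title{Smoothed analysis of robust graph isomorphism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Robust graph isomorphism asks for the correspondence between a graph and a relabeled copy of it in which some edges have been edited. The problem is believed to be intractable in the worst case. We show that it has polynomial smoothed complexity. Take any $n$-vertex graph, sparse or dense, and flip $n(\log\log n)^{O(1)}$ random pairs. Then let an adversary inspect the result, edit any $n$ pairs, and relabel the vertices. A deterministic polynomial-time algorithm recovers the relabeling on all but $o(n)$ vertices. The number of random flips is optimal up to the power of $\log\log n$.

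Our second result applies when the flip probability $p$ satisfies $np\ge(1+\xi)\log n$, that is, down to the connectivity threshold. There the algorithm misplaces $O(k/(np))$ vertices after $k$ edits, which is optimal, and it misplaces none if no vertex is edited heavily.

Previous smoothed analyses, due to Gaudio, R\'acz, and Sridhar and to Anastos, Kwan, and Moore, require an exact copy. Our proof uses convex projections to extract from an arbitrary graph bounded matrices with small entries that are stable under edits. A tensor version of the Bourgain--Tzafriri paving theorem then shows that a semidefinite relaxation built from these matrices is nearly integral.
\end{abstract}

\section{Introduction}\label{sec:intro}

Graph isomorphism is solvable in quasipolynomial time~\cite{Babai}, with exponents that have recently been improved~\cite{HJ,GI26}, and it is easy for almost all graphs~\cite{BES}. Gaudio, R\'acz, and Sridhar~\cite{GRS} began its smoothed analysis in the sense of Spielman and Teng~\cite{ST}. Write $G_0\oplus Z$ for the graph obtained from $G_0$ by flipping the pairs in $Z$, and let $Z\sim G(n,p)$. They showed that $G_0\oplus Z$ has an efficient canonical labeling with high probability when $G_0$ has small $2$-neighborhoods and $\log^2 n\ll np\ll n/\log^3n$. Anastos, Kwan, and Moore~\cite{AKM} extended this to every $G_0$ and every $p\in[100/n,1/2]$.

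These results concern exact copies. When the two graphs are different observations of one network, they are only nearly isomorphic, and the problem becomes much harder. Computing the edit distance between two graphs is NP-hard even for trees~\cite{GRW}. O'Donnell, Wright, Wu, and Zhou~\cite{OWWZ} showed, under Feige's random 3XOR hypothesis, that no efficient algorithm distinguishes nearly isomorphic graphs from graphs that are far from isomorphic. The extension of smoothed-analysis techniques to noisy copies was proposed in~\cite{GRS}, in the setting of correlated random graphs. The question we study is the following: does a slight random perturbation of an \emph{arbitrary} graph make it possible to align it with \emph{any} nearby graph? We show that it does.

\subsection{Robust isomorphism of randomly perturbed graphs}

Let $G$ and $H$ be graphs on $[n]$ and let $\pi$ be a permutation. A pair $\{u,v\}$ is \emph{edited} under $\pi$ if exactly one of $uv\in G$ and $\pi(u)\pi(v)\in H$ holds. Our algorithms receive $G$, $H$, and $p$. They know nothing about $G_0$.

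\begin{theorem}\label{thm:main}
There are an absolute constant $C$ and a deterministic polynomial-time algorithm with the following property. Let $G_0$ be any graph on $[n]$, let $np\ge(\log\log n)^C$ and $p\le1/2$, and let $G=G_0\oplus Z$ with $Z\sim G(n,p)$. With high probability, the following holds for every graph $H$ and every permutation $\pi$. If the number of edited pairs is at most
\begin{equation}\label{eq:budget}
\frac{n\sqrt{np}}{(\log\log n)^C},
\end{equation}
then the algorithm outputs a permutation that agrees with $\pi$ on all but $O(n/\log\log n)$ vertices.
\end{theorem}

The graph $H$ may be chosen with full knowledge of $G_0$ and $Z$. Taking $np=(\log\log n)^{2C}$, we see that $n(\log\log n)^{O(1)}$ random flips protect every graph against $n$ adversarial edits. At least order $n$ flips are necessary, since otherwise the adversary can undo all of them, and for empty $G_0$ this leaves no information about $\pi$. The proof gives $C=601$, which we have not tried to optimize.

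\subsection{Exact recovery above the connectivity threshold}

Let $\kappa_v$ be the number of edited pairs that contain $v$.

\begin{theorem}\label{thm:exact}
Fix $\xi>0$. There are constants $c_\xi,C_\xi>0$ such that the following holds. In the setting of Theorem~\ref{thm:main}, assume in addition that $np\ge(1+\xi)\log n$. Then the number of vertices misplaced by the algorithm can be reduced, in polynomial time, to at most
\[
\frac{C_\xi}{np}\sum_{v\,:\,\kappa_v>c_\xi np}\kappa_v .
\]
In particular, $k$ edits cause $O(k/(np))$ errors, and $\pi$ is recovered exactly if $\max_v\kappa_v\le c_\xi np$.
\end{theorem}

Both the threshold and the error bound are sharp for empty $G_0$. If $np\le(1-\xi)\log n$, then $G$ has many isolated vertices, and exact recovery is impossible even without edits. Above the threshold, exchanging the neighborhoods of two vertices costs $O(np)$ edits, so $k$ edits can hide order $k/(np)$ transpositions.

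The bound~\eqref{eq:budget} is used only to ensure that the degrees in $H$ say something about the degrees in $G$. Far more edits are allowed when this is the case.

\begin{theorem}\label{thm:general}
Let $d=np$ and $\eps=1/\log\log n$, and suppose that the algorithms also receive a vector $b\in\mathbb{Q}^n$. Theorems~\ref{thm:main} and~\ref{thm:exact} remain true, simultaneously for all $(H,\pi,b)$, if the bound~\eqref{eq:budget} on the number $k$ of edited pairs is replaced by
\begin{equation}\label{eq:close}
k\le\eps^{600}dn
\qquad\text{and}\qquad
\sum_{v}\min\big\{d,\ (\deg_G(v)-b_{\pi(v)})^2\big\}\le\eps^{600}dn .
\end{equation}
\end{theorem}

Since $\min\{d,x^2\}\le\sqrt d\,|x|$, the bound~\eqref{eq:budget} with $C=601$ implies~\eqref{eq:close} for $b=\deg_H$ and large $n$. It therefore suffices to prove the two theorems under~\eqref{eq:close}.

\subsection{Implications and connections to related problems}

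Our first consequence is a smoothed analysis of graph matching under random noise.

\begin{corollary}\label{cor:noise}
Let $G$ be as in Theorem~\ref{thm:main}. Obtain $H$ from $G$ by flipping each pair independently with a known probability $q\le p/(\log\log n)^{C}$ and then applying a permutation $\pi$. With high probability, $\pi$ can be recovered in polynomial time on all but $o(n)$ vertices, and on all vertices if $np\ge(1+\xi)\log n$.
\end{corollary}

\begin{proof}
Set $b_v=(\deg_H(v)-q(n-1))/(1-2q)$. Given $G$, the variable $b_{\pi(v)}$ has mean $\deg_G(v)$ and variance at most $2nq\le2\eps^{601}d$. Also $\E k\le\eps^{601}dn$. Markov's inequality gives~\eqref{eq:close} with high probability. If $d\ge\log n$, a Chernoff bound gives $\P(\kappa_v>c_\xi d)\le(e\eps/c_\xi)^{c_\xi d}=n^{-\omega(1)}$. Now apply Theorem~\ref{thm:general}.
\end{proof}

Second, a smoothed graph can be tested for near-isomorphism against an arbitrary graph.

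\begin{corollary}\label{cor:test}
Let $G$ be as in Theorem~\ref{thm:main}. With high probability, for every $H$ and every $k$ not exceeding~\eqref{eq:budget}, a polynomial-time algorithm does one of two things. Either it correctly reports that every permutation has more than $k$ edited pairs, or it outputs a permutation and a set of $o(n)$ vertices that meets all but $3k$ of its edited pairs.
\end{corollary}

\begin{proof}
Let $\hat\pi$ be the output in Theorem~\ref{thm:main}; the proof shows that it has at most $6\eps n$ errors. Consider the linear constraints $x_u+x_v+z_{uv}\ge1$, one for each pair edited under $\hat\pi$, together with $x,z\ge0$, $\sum x_u\le6\eps n$, and $\sum z_{uv}\le k$. They are feasible if some permutation has at most $k$ edited pairs. Given a solution, output $\hat\pi$ and $\{u:x_u\ge1/3\}$.
\end{proof}

Efficient graph matching has mostly been studied for correlated Erd\H{o}s--R\'enyi graphs. After the degree profile algorithm of Ding, Ma, Wu, and Xu~\cite{DMWX}, constant noise rates were reached in~\cite{MRT,MWXY,GML,DL}. For that model these works tolerate more random noise than Corollary~\ref{cor:noise} does, but their analyses rely on the Erd\H{o}s--R\'enyi structure. The closest result we know beyond it is due to Ding, Fei, and Wang~\cite{DFW}. They allow arbitrary independent edge probabilities that are bounded away from $1$, with expected degrees $\Omega(\log^2n)$ and random noise of relative rate $O(\log^{-2}n)$. In our setting the edges of $G_0$ have probability $1-p$, the perturbation can have degree far below $\log n$, and the edits are adaptive. In the worst case, the edit distance can be approximated within an additive $\alpha n^2$, for fixed $\alpha>0$, in quasipolynomial time~\cite{AFK}, and in polynomial time for graphs of bounded VC dimension~\cite{DGNN}. This is much coarser than the scale considered here.

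We leave two questions open. Can the powers of $\log\log n$ be removed, so that $O(n)$ flips protect against $\Omega(n)$ edits? Can the condition on degrees in~\eqref{eq:close} be dropped when $np$ is a power of $n$?

\subsection{Notation and outline}

Throughout, $\eps=1/\log\log n$, logarithms are natural, and $n$ is large. An event holds with high probability if its probability tends to $1$ uniformly in $G_0$ and $p$. We identify a graph with its edge set. For a matrix $Y$, we write $Y_u$ for its $u$th row, $\|Y\|$ for its operator norm, and $\|Y\|_F$ for its Frobenius norm. We call a symmetric $n\times n$ matrix $Y$ a \emph{flat contraction} if $\|Y\|\le1$ and $|Y_{uv}|\le\log^{-3}n$ for all $u,v$.

Section~\ref{sec:ideas} describes the proofs, and Section~\ref{sec:prelim} collects standard tools. Theorem~\ref{thm:main} is proved in Section~\ref{sec:main}, using three propositions that are established in Section~\ref{sec:support}. Theorem~\ref{thm:exact} is proved in Section~\ref{sec:exact}.

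\section{Proof ideas}\label{sec:ideas}

\subsection{Rigidity from random colors}

We take from~\cite{GRS} the idea that the degrees of a perturbed graph, reduced modulo a small number, behave like independent random colors. Refining these colors is not an option, because a few edits can change every refined color. Instead we solve a semidefinite relaxation which asks for a matching that approximately preserves both the colors and a matrix $Y$ derived from the graph.

Suppose that $Y$ is a flat contraction, independent of the colors. A solution of the relaxation can be viewed as a family of vectors indexed by pairs $(u,v)$. These vectors are essentially supported on pairs of equal color, and they correlate with their images under $Y\otimes Y$. We show that the part of $Y\otimes Y$ indexed by \emph{distinct} vertices of equal color has small norm. Hence the solution must concentrate on the true pairs, at least at those vertices whose row in $Y$ is not too short.

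Matrix concentration gives such a norm bound when there are polylogarithmically many colors. The degrees supply only $(\log\log n)^{O(1)}$ of them. We close this gap with the polynomial extrapolation argument of Bourgain and Tzafriri~\cite{BT}, in the form given by Tropp~\cite{TroppPaving}, which we adapt to block matrices.

\subsection{Stable matrices from an arbitrary graph}

The main difficulty is to find $Y$. It must be a Lipschitz function of the graph and have few short rows, whatever $G_0$ is. Our first candidate is the Euclidean projection of the scaled adjacency matrix onto a convex set of flat contractions. If many of its rows are short, then few constraints of the projection are active. A dimension count then shows that flipping a typical pair changes the projection essentially in that one entry. So the projection strips away the dense part of $G_0$ and exposes the random flips.

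When $np$ is small, the exposed flips lie in a graph of polylogarithmic degree, most of which may still come from $G_0$. The flips lie on no short cycles of this graph. A second projection, onto a polytope of cycle inequalities, removes all short cycles in a Lipschitz way and keeps the flips. Paths of length $O(\log\log n)$ in the remaining graph give a second flat contraction. Almost every vertex has a long enough row in one of the two matrices.

\subsection{From almost exact to exact recovery}

In a dense graph, $o(n)$ wrongly matched vertices can hide the $np$ flips at any given vertex. We therefore solve a second relaxation, which minimizes the number of edits among matchings close to the first estimate. If such a matching moves a vertex, then it pays for order $np$ edits unless it also moves many of that vertex's neighbors in $Z$. The spectral gap of $Z$ shows that the second alternative cannot occur often.

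\section{Preliminaries}\label{sec:prelim}

\subsection{Probability bounds}

Besides scalar Chernoff bounds, we use the following form of the matrix Chernoff inequality.

\begin{lemma}[{\cite[Section 5]{TroppTail}}]\label{lem:chernoff}
Let $X_a$ be independent positive semidefinite matrices of dimension at most $D$, with $\|X_a\|\le r$ and $\|\sum_a\E X_a\|\le s$. Then $\P(\|\sum_aX_a\|>2s+rx)\le De^{-x}$ for all $x>0$.
\end{lemma}

If $Z\sim G(n,p)$ and $d=np\ge(1+\xi)\log n$, then with high probability $Z$ has minimum degree at least $a_0d$ for a constant $a_0=a_0(\xi)>0$ (see, e.g.,~\cite{GRS}). Moreover, with high probability its adjacency matrix satisfies $\|Z-pJ\|=O(\sqrt d)$, where $J$ is the all-ones matrix~\cite[Theorem 5.2]{LR}.

\subsection{Projections}

All projections are taken in the Frobenius norm. If $P$ is the projection onto a closed convex set $\mathcal K$, then $P$ and $I-P$ are both $1$-Lipschitz. A point $S\in\mathcal K$ equals $P(A)$ if and only if $\langle A-S,S'-S\rangle\le0$ for all $S'\in\mathcal K$. Truncating the eigenvalues of a symmetric matrix to $[-L,L]$ is the projection onto the operator norm ball of radius $L$.

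\subsection{Pseudo-permutations}

We use the standard doubly nonnegative relaxation of quadratic assignment; see~\cite{ZKRW} and, in the context of isomorphism,~\cite{MRV}. A \emph{pseudo-permutation} is a positive semidefinite matrix $M=(M_{uv,wz})$, indexed by ordered pairs and with nonnegative entries, such that $\mu_{uv}:=M_{uv,uv}$ is doubly stochastic and
\begin{equation}\label{eq:marginals}
\sum_zM_{uv,wz}=\mu_{uv}\quad\text{for all }u,v,w,
\qquad
\sum_wM_{uv,wz}=\mu_{uv}\quad\text{for all }u,v,z.
\end{equation}
A permutation $\pi$ corresponds to $M_{uv,wz}=\mathbf 1(\pi(u)=v,\pi(w)=z)$. Note that $\tr M=n$. Taking $w=u$ in~\eqref{eq:marginals} shows that $M_{uv,uz}=0$ for $z\ne v$.

For symmetric matrices $U$ and $V$, define
\[
\cE_M(U,V):=\sum_{u,v,w,z}M_{uv,wz}(U_{uw}-V_{vz})^2 .
\]
Summing $M_{uv,wz}$ over $(v,z)$, or over $(u,w)$, gives $1$. Hence
\begin{equation}\label{eq:triangle}
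\cE_M(U',V')^{1/2}\le\cE_M(U,V)^{1/2}+\|U-U'\|_F+\|V-V'\|_F .
\end{equation}
To \emph{round} $M$, we match $u$ to $v$ whenever $\mu_{uv}>1/2$ and complete the matching arbitrarily. The result differs from the identity on at most $2\sum_{u\ne v}\mu_{uv}$ vertices.

Each convex program below has a polynomial-time separation oracle, so the ellipsoid method solves it with error $2^{-n}$ in the objective and the constraints~\cite{GLS}. Such errors change our estimates by $2^{-\Omega(n)}$, and we argue with exact solutions.

\section{Almost exact recovery: Proof of Theorem~\ref{thm:main}}\label{sec:main}

\subsection{Three ingredients}

The first ingredient provides the stable matrices.

\begin{proposition}\label{prop:features}
Let $d=np\ge\eps^{-6}$ and $p\le\eps^3$. There is a polynomial-time computable map $G\mapsto(Y^1(G),Y^2(G))$, depending only on $n$ and $p$ and commuting with relabelings, with the following properties.
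\begin{enumerate}
\item For every graph $G$, both $Y^1(G)$ and $Y^2(G)$ are flat contractions.
\item For all graphs $G$ and $G'$, we have $\sum_j\|Y^j(G)-Y^j(G')\|_F^2\le\eps^{-10}|G\oplus G'|/d$.
\item For every $G_0$, if $G=G_0\oplus Z$ with $Z\sim G(n,p)$, then with high probability all but $2\eps n$ vertices $u$ satisfy $\max_j\|Y^j(G)_u\|^2\ge\eps^5$.
\end{enumerate}
\end{proposition}

The second says that degrees can be coupled with independent colors.

\begin{proposition}\label{prop:labels}
Let $\tau\in(0,1/10)$ satisfy $\tau n\to\infty$, let $p\le1/2$, and let $h\le\tau\sqrt{np}$ be a positive integer. For any graph $G_1$, the graph $G=G_1\oplus Z$ with $Z\sim G(n,p)$ can be coupled with independent uniform variables $\theta_1,\dots,\theta_n\in\{0,\dots,h-1\}$ so that, with high probability, $\theta_u\equiv\deg_G(u)\pmod h$ for all but $3\tau n$ vertices $u$.
\end{proposition}

The third is the paving estimate. We index $Y\otimes Y$ by ordered pairs, so that its $(uv,wz)$ entry is $Y_{uw}Y_{vz}$. Given colorings $\alpha,\beta:[n]\to[K]$, partition the ordered pairs into
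\[
\cD:=\{(u,u):u\in[n]\},\qquad
\cO:=\{(u,v):u\ne v,\ \alpha_u=\alpha_v,\ \beta_u=\beta_v\},
\]
and the set $\cB$ of the remaining pairs.

\begin{proposition}\label{prop:paving}
Let $Y$ be a flat contraction, let $K\le\log n$, and let $\alpha$ and $\beta$ be independent uniformly random colorings. With probability at least $1-2n^{-2}$, the submatrix of $Y\otimes Y$ with rows $\cO$ and columns $\cO\cup\cD$ has norm $O(K^{-1/8})$.
\end{proposition}

\subsection{The algorithm}

Let $d=np\ge\eps^{-600}$. Set
\[
p_1:=\eps^3p,\qquad\lambda:=\eps^{283}\sqrt d,\qquad\varphi(x,y):=\min\{1,|x-y|/\lambda\}.
\]
The algorithm has three steps.
\begin{enumerate}
\item Compute the matrices of Proposition~\ref{prop:features}, with parameter $p_1$, for $G$ and for $H$.
\item Find a pseudo-permutation $M$ that minimizes
\begin{equation}\label{eq:sdp1}
\sum_{j=1}^2\cE_M\big(Y^j(G),Y^j(H)\big)+\sum_{u,v}\mu_{uv}\,\varphi(\deg_G(u),b_v).
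\end{equation}
\item Round $M$ to a permutation $\hat\pi$.
\end{enumerate}

\subsection{Proving that the relaxation is nearly integral}

\begin{proof}[Proof of Theorem~\ref{thm:main}, under~\eqref{eq:close}]
We show that $\hat\pi$ has at most $6\eps n$ errors. Define
\[
\tau:=\eps^{14},\qquad p_2:=\eps^{28}p,\qquad K:=\lceil\eps^{-120}\rceil,\qquad\ell:=\lfloor\tau\sqrt{np_2}/K^2\rfloor .
\]
Then $\ell=(1+o(1))\eps^{268}\sqrt d$, so $1\le\lambda=o(\tau\ell)$.

\emph{The good event.} Choose $p_0\in[0,1/2]$ such that $1-2p=(1-2p_0)(1-2p_1)(1-2p_2)$. We may write $Z=Z_0\oplus Z_1\oplus Z_2$ with independent $Z_i\sim G(n,p_i)$. Let $G_1=G_0\oplus Z_0\oplus Z_1$ and $Y^j=Y^j(G_1)$.

Conditionally on $G_1$, apply Proposition~\ref{prop:labels} to $Z_2$ with $h=K^2\ell$. The resulting vector $\theta$ is independent of $G_1$. Read $\lfloor\theta_u/\ell\rfloor$ as a pair of colors $(\alpha_u,\beta_u)\in[K]^2$. Call $u$ \emph{safe} if $\theta_u\equiv\deg_G(u)\pmod h$ and the residue of $\theta_u$ modulo $\ell$ lies in $[\lambda,\ell-1-\lambda]$. With high probability, all of the following hold.
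\begin{itemize}
\item[(a)] All but $2\eps n$ vertices satisfy $\max_j\|Y^j_u\|^2\ge\eps^5$.
\item[(b)] We have $|Z_2|\le p_2n^2$, and hence $\|Y^j(G)-Y^j\|_F^2\le\eps^{15}n\le\tau n$ for $j=1,2$.
\item[(c)] All but $4\tau n$ vertices are safe.
\item[(d)] For $j=1,2$, the submatrix of $Y^j\otimes Y^j$ in Proposition~\ref{prop:paving} has norm at most $\tau$.
\end{itemize}
None of these events involves $H$, $\pi$, or $b$. The rest of the proof is deterministic.

\emph{Comparing $G_1$ with itself.} Let $(H,\pi,b)$ satisfy~\eqref{eq:close}. By relabeling $H$, we may assume that $\pi$ is the identity. Proposition~\ref{prop:features} gives $\sum_j\|Y^j(G)-Y^j(H)\|_F^2\le\tau n$. Since $\lambda^2\le d$, we also have
\[
\sum_v\varphi(\deg_G(v),b_v)^2\le\eps^{600}dn/\lambda^2\le\tau^2n,
\]
and so $\sum_v\varphi(\deg_G(v),b_v)\le\tau n$ by Cauchy--Schwarz. Thus the identity has value at most $2\tau n$ in~\eqref{eq:sdp1}.

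Let $M$ be any pseudo-permutation of value at most $3\tau n$. By~\eqref{eq:triangle}, (b), and the triangle inequality for $\varphi$,
\begin{equation}\label{eq:energy}
\cE_M(Y^j,Y^j)\le25\tau n,\qquad\sum_{u,v}\mu_{uv}\,\varphi(\deg_G(u),\deg_G(v))\le4\tau n .
\end{equation}
If $(u,v)\in\cB$ and both vertices are safe, then their degrees differ by at least $\lambda$. Therefore (c) and~\eqref{eq:energy} give
\begin{equation}\label{eq:B}
\mu(\cB):=\sum_{(u,v)\in\cB}\mu_{uv}\le4\tau n+8\tau n\le16\tau n .
\end{equation}

\emph{Bounding the mass on $\cO$.} Fix $j$ and write $Y=Y^j$. In $\cE_M(Y,Y)$, keep only the terms with $(u,v)\in\cO$, and expand the square using~\eqref{eq:marginals}. This gives
\[
\cE_M(Y,Y)\ge\sum_{(u,v)\in\cO}\mu_{uv}\big(\|Y_u\|^2+\|Y_v\|^2\big)-2\sum_{(u,v)\in\cO}\ \sum_{w,z}M_{uv,wz}Y_{uw}Y_{vz}.
\]
Write $M=\sum_ix^i(x^i)^{\top}$, and let $x^i_{\cO}$ and $x^i_{\cB}$ denote restrictions to the indicated coordinates. The last double sum equals $\sum_i\langle x^i_{\cO},(Y\otimes Y)x^i\rangle$. Split $x^i$ into its parts on $\cO\cup\cD$ and on $\cB$. By (d), the bound $\|Y\otimes Y\|\le1$, and~\eqref{eq:B}, this sum is at most
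\[
\sum_i\big(\tau\|x^i\|^2+\|x^i\|\,\|x^i_{\cB}\|\big)\le\tau n+\sqrt{n\,\mu(\cB)}\le\tau n+4\sqrt\tau\,n .
\]
Together with~\eqref{eq:energy}, we obtain $\sum_{(u,v)\in\cO}\mu_{uv}\|Y^j_u\|^2\le35\sqrt\tau\,n=35\eps^7n$. Summing over $j$ and using (a) gives $\mu(\cO)\le70\eps^2n+2\eps n$. Hence $\sum_{u\ne v}\mu_{uv}=\mu(\cO)+\mu(\cB)\le3\eps n$, and rounding makes at most $6\eps n$ errors.
\end{proof}

\section{Proofs of supporting results}\label{sec:support}

\subsection{Exposing the random flips}\label{sec:expose}

This subsection and the next prove Proposition~\ref{prop:features}. Let
\[
\Delta:=\max\{d,\log^6n\},\qquad t:=\lceil3\log\log n\rceil .
\]
We speak of the \emph{dense case} if $d\ge\log^6n$ and of the \emph{sparse case} otherwise. Set $g:=1$ in the dense case and $g:=2t^2+1$ in the sparse case.

For a graph $G$ with adjacency matrix $A$, let $S=S(G)$ be the projection of $A$ onto
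\[
\mathcal K:=\big\{X\text{ symmetric}:\ \|X\|\le4\sqrt\Delta,\ |X_{uv}|\le4\text{ for all }u,v\big\},
\]
and let $Y^1(G):=S/(4\sqrt\Delta)$. This is a flat contraction, and $\|Y^1(G)-Y^1(G')\|_F^2\le|G\oplus G'|/(8d)$.

Let $\Gamma^-(G)$ be the graph of the pairs with $|S_{uv}|\ge1/10$. Each row of $S$ has squared norm at most $16\Delta$, so $\Gamma^-(G)$ has maximum degree at most $1600\Delta$. For a pair $e=\{u,v\}$, let $E_e$ be the change in $A$ caused by flipping $e$. Thus $E_e$ has two nonzero entries, both equal to $1$ or both equal to $-1$. Call $e$ \emph{responsive in $G$} if $u$ and $v$ are at distance more than $g$ in $\Gamma^-(G)$ and
\begin{equation}\label{eq:response}
\|S(G\oplus e)-S(G)-E_e\|_F\le1/10 .
\end{equation}

\begin{lemma}\label{lem:response}
For every graph $G$, among the pairs $\{u,v\}$ with $\|Y^1_u\|,\|Y^1_v\|\le\eps$, the number that are not responsive is $O(dn)$ in the dense case and at most $n^{1+o(1)}$ in the sparse case.
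\end{lemma}

\begin{proof}
At most $n(1600\Delta+1)^g$ pairs violate the distance condition, which is within the claimed bounds. It remains to show that~\eqref{eq:response} fails for at most $1600\Delta n$ of the pairs in question.

Let $\Pi$ be the spectral projection of $S$ for the interval $[-2\sqrt\Delta,2\sqrt\Delta]$. Let $\cF_0$ be the space of symmetric matrices $X$ with $X=\Pi X\Pi$. Let $\cF\subseteq\cF_0$ consist of those that vanish at every entry where $|S_{uv}|>2$. Since $\|S\|_F^2\le16\Delta n$, the orthogonal complement $\cF_1$ of $\cF$ in $\cF_0$ has dimension at most $4\Delta n$.

If $X\in\cF$ and $\|X\|_F\le2$, then $S\pm X\in\mathcal K$. Hence $A-S$ is orthogonal to $\cF$, and the projection of $A+X$ onto $\mathcal K$ is $S+X$. Take $X$ to be the orthogonal projection of $E_e$ onto $\cF$. The identity minus the projection onto $\mathcal K$ is $1$-Lipschitz. Comparing its values at $A+E_e$ and $A+X$, we find that
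\begin{equation}\label{eq:resp2}
\|S(G\oplus e)-S-E_e\|_F^2\le\|E_e-X\|_F^2=\big(2-\|\Pi E_e\Pi\|_F^2\big)+\|P_{\cF_1}E_e\|_F^2 .
\end{equation}
We have $I-\Pi\preceq4(Y^1)^2$, so $\Pi_{uu},\Pi_{vv}\ge1-4\eps^2$. Also $\|\Pi E_e\Pi\|_F^2=2\Pi_{uu}\Pi_{vv}+2\Pi_{uv}^2$. The first term on the right of~\eqref{eq:resp2} is therefore at most $16\eps^2\le1/200$. The matrices $E_e/\sqrt2$ are orthonormal, so $\sum_e\|P_{\cF_1}E_e\|_F^2\le2\dim\cF_1\le8\Delta n$. The second term thus exceeds $1/200$ for at most $1600\Delta n$ pairs.
\end{proof}

Now let $G=G_0\oplus Z$ with $Z\sim G(n,p)$. Call a vertex $u$ \emph{light} if $\|Y^1(G)_u\|<\eps/10$. Call a pair $e\in Z$ \emph{exposed} if both of its ends are light and $e$ is responsive in $G\oplus e$. An exposed pair satisfies $|S(G)_e|\ge4/5$.

\begin{lemma}\label{lem:exposed}
With high probability, every set of at least $\eps n$ light vertices contains at least $\eps^2dn/8$ exposed pairs.
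\end{lemma}

\begin{proof}
Since $\eps^2d\to\infty$, a Chernoff bound and a union bound show that, with high probability, every set of at least $\eps n$ vertices contains at least $\eps^2dn/4$ pairs of $Z$.

Call $e\in Z$ \emph{bad} if its ends are light but $e$ is not exposed. One flip changes a row norm of $Y^1$ by at most $\Delta^{-1/2}\le\eps/2$. So if $e$ is bad, then it is one of the nonresponsive pairs counted by Lemma~\ref{lem:response} for the graph $G\oplus e$. Removing $e$ from $Z$ multiplies the probability of an outcome by $(1-p)/p$. It follows that the expected number of bad pairs is at most $p/(1-p)$ times the bound in Lemma~\ref{lem:response}. This is $O(\eps^3dn)$ in the dense case and $n^{o(1)}$ in the sparse case. By Markov's inequality, with high probability at most $\eps^2dn/8$ pairs are bad.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:features} in the dense case]
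Set $Y^2=0$. Only the third property remains. An exposed pair has $(Y^1_e)^2\ge1/(25d)$. If there were at least $\eps n$ light vertices, then by Lemma~\ref{lem:exposed} their squared row norms would sum to at least $\eps^2n/100$. This contradicts the definition of lightness. Every other vertex has $\|Y^1_u\|^2\ge\eps^2/100\ge\eps^5$.
\end{proof}

\subsection{Removing short cycles and spreading along paths}

In the sparse case, let $\sigma:=\eps^5$ and $L:=2(t+1)$. We construct $Y^2$ in five steps.
\begin{enumerate}
\item Let $\Gamma$ have zero diagonal and off-diagonal entries $\Gamma_e=\phi(|S_e|)$. Here $\phi$ equals $0$ on $[0,1/5]$, equals $1$ on $[4/5,\infty)$, and is linear in between.
\item Let $Q$ be the projection of $\Gamma$ onto the set of symmetric matrices with zero diagonal and entries in $[0,1]$ that satisfy
\[
\sum_{e\in\mathcal C}Q_e\le|\mathcal C|-1\quad\text{for every cycle $\mathcal C$ of the complete graph with }|\mathcal C|\le g .
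\]
Set $\Gamma'_e:=\max\{0,gQ_e-g+1\}$.
\item Let $W$ be the projection of $d^{-1/2}\Gamma'$ onto the set of symmetric matrices whose rows have norm at most $1$. Put $\rho_x:=\|W_x\|^2$, $r_x:=\max\{\rho_x,\sigma\}^{1/2}$, and $U_{xy}:=W_{xy}/r_x$.
\item Give a path $P=(x_0,\dots,x_t)$ on distinct vertices the weight
\[
\omega(P):=\frac{W_{x_0x_1}\cdots W_{x_{t-1}x_t}}{r_{x_1}\cdots r_{x_{t-1}}}=r_{x_0}\prod_{i=1}^tU_{x_{i-1}x_i}.
\]
Let $N_{uv}$ be the total weight of such paths from $u$ to $v$. The matrix $N$ is symmetric.
\item Let $\bar N$ be $N$ with its eigenvalues truncated to $[-L,L]$, and set $Y^2(G):=\bar N/L$.
\end{enumerate}

We have $Q\le\Gamma$ and $0\le W\le d^{-1/2}\Gamma'$ entrywise. Indeed, moving an entry into the stated range preserves feasibility and brings the matrix closer to the one being projected. An edge in the support of $\Gamma'$ has $Q_e>1-1/g$, so the cycle inequalities show that \emph{the support of $W$ has girth more than $g$}. In particular, any two vertices are joined by at most one path of length $t$ and nonzero weight. The rows of $U$ have norm at most $1$, its entries are at most $(d\sigma)^{-1/2}\le1/e$, and $r_x\le1$.

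The construction commutes with relabelings and takes polynomial time. Violated cycle inequalities can be found by computing shortest paths with a bounded number of edges for the lengths $1-Q_e$. The support of $W$ has degree $O(\Delta)$, so there are $n^{1+o(1)}$ paths in Step~4.

\begin{lemma}\label{lem:flat}
The matrix $Y^2$ is a flat contraction, and $\|(N-\bar N)_u\|\le L2^{-t}$ for every $u$.
\end{lemma}

\begin{proof}
We first show that
\begin{equation}\label{eq:moment}
(N^{2t})_{uu}\le(t+1)^{2t}.
\end{equation}
The left side involves only paths within distance $t^2$ of $u$ in the support of $W$. By the girth bound, this ball is a tree. It suffices to show that the path matrix of this tree has norm at most $t+1$, which we do by the argument of Haagerup~\cite{Haagerup}.

Root the tree, and let $U_\downarrow$ keep only the entries of $U$ from a parent to a child. The rows of $U_\downarrow$ have disjoint supports and norm at most $1$, so $\|U_\downarrow\|\le1$. A path of length $t$ goes up $a$ steps to a vertex $x$ and then down $t-a$ steps. Its weight is $r_x$ times the product of the entries of $U_\downarrow$ along the two branches leaving $x$. The path matrix is therefore entrywise at most $\sum_{a=0}^t(U_\downarrow^a)^{\top}U_\downarrow^{t-a}$. All these matrices are nonnegative, so~\eqref{eq:moment} follows.

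Let $f(x):=\max\{|x|-L,0\}$. Then $f(x)\le L(x/L)^{2t}$ and $f(x)^2\le L^2(x/L)^{2t}$. By~\eqref{eq:moment},
\[
|(N-\bar N)_{uv}|\le\big(f(N)_{uu}f(N)_{vv}\big)^{1/2}\le L4^{-t},\qquad
\|(N-\bar N)_u\|^2=\big(f(N)^2\big)_{uu}\le L^24^{-t}.
\]
Since $0\le N_{uv}\le e^{-t}$, we get $|Y^2_{uv}|\le e^{-t}/L+4^{-t}\le e^{-t}\le\log^{-3}n$. Finally, $\|Y^2\|\le1$ by construction.
\end{proof}

\begin{lemma}\label{lem:lipschitz}
For all graphs $G$ and $\tilde G$, we have $\|Y^2(G)-Y^2(\tilde G)\|_F^2=O(\eps^{-9})\,|G\oplus\tilde G|/d$.
\end{lemma}

\begin{proof}
We mark the objects built from $\tilde G$ with a tilde. Projections are $1$-Lipschitz, so Steps 1 to 3 give $\|W-\tilde W\|_F\le\frac53gd^{-1/2}\|A-\tilde A\|_F$.

Each entry of $N$ or $\tilde N$ comes from at most one path. Using $(x-y)^2\le x^2+y^2$ for $x,y\ge0$ when the two paths differ, we obtain $\|N-\tilde N\|_F^2\le\sum_P(\omega(P)-\tilde\omega(P))^2$. Expand
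\[
\omega(P)-\tilde\omega(P)=(r_{x_0}-\tilde r_{x_0})\prod_{j}\tilde U_{x_{j-1}x_j}
+\sum_{i=1}^tr_{x_0}\prod_{j<i}U_{x_{j-1}x_j}\,(U-\tilde U)_{x_{i-1}x_i}\prod_{j>i}\tilde U_{x_{j-1}x_j}.
\]
We bound the $\ell_2$ norm of each of these $t+1$ terms, summing over all sequences $x_0,\dots,x_t$. The factors $\tilde U$ can be summed out from the right because the rows of $\tilde U$ have norm at most $1$. The factors $U$ can be summed out from the left because $\sum_xr_x^2U_{xy}^2=\rho_y\le r_y^2$. So the first term has norm at most $\|r-\tilde r\|\le\|W-\tilde W\|_F$, and each other term has norm at most $\|U-\tilde U\|_F$.

The row $U_x$ is $\sigma^{-1/2}$ times the projection of $W_x$ onto the ball of radius $\sqrt\sigma$. Hence $\|U-\tilde U\|_F\le\sigma^{-1/2}\|W-\tilde W\|_F$, and $\|N-\tilde N\|_F\le(t+1)\sigma^{-1/2}\|W-\tilde W\|_F$. Step~5 is $(1/L)$-Lipschitz. The lemma follows since $g^2/\sigma=O(\eps^{-9})$.
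\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:features} in the sparse case]
The first two properties follow from Lemmas~\ref{lem:flat} and~\ref{lem:lipschitz} and the corresponding facts about $Y^1$. For the third, assume the conclusion of Lemma~\ref{lem:exposed}.

\emph{Exposed pairs survive.} Let $e=\{u,v\}$ be exposed, so that $\Gamma_e=1$. By~\eqref{eq:response}, every other pair in the support of $\Gamma$ belongs to $\Gamma^-(G\oplus e)$, where $u$ and $v$ are at distance more than $g$. Thus every cycle of length at most $g$ through $e$ contains a pair on which $\Gamma$, and hence $Q$, vanishes. Raising $Q_e$ to $1$ therefore violates no constraint, and so $Q_e=\Gamma'_e=1$. If moreover $\rho_u,\rho_v<1$, then no constraint of Step~3 involving $W_e$ is active, and $W_e=d^{-1/2}$.

Let $T$ be the set of light vertices with $\rho_u<\eps^2/4$. If $|T|\ge\eps n$, then $T$ contains at least $\eps^2dn/8$ exposed pairs, and $\sum_{u\in T}\rho_u\ge\eps^2n/4$. This is a contradiction, so $|T|<\eps n$.

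\emph{Paths preserve row norms.} Consider the measure on walks in the support of $W$ given by
\[
\nu(x_0,\dots,x_t):=\rho_{x_0}\prod_{i=1}^t\frac{W_{x_{i-1}x_i}^2}{\rho_{x_{i-1}}}.
\]
This is a stationary reversible walk, and each $x_i$ has marginal $\rho$. The walks that visit a vertex with $\rho_x<\sigma$ at an interior time have measure at most $t\sigma n$. The walks that backtrack have measure at most $t\sum_{x,y}W_{xy}^4/\rho_y\le tn/d$. By the girth bound, every other walk is a path $P$, and it has $\omega(P)^2=\nu(P)$. Since $\|N_u\|^2\le\rho_u$ for all $u$, and
\[
\sum_u\big(\rho_u-\|N_u\|^2\big)\le t(\sigma+1/d)n\le8\eps^4n,
\]
at most $64\eps^2n\le\eps n$ vertices have both $\rho_u\ge\eps^2/4$ and $\|N_u\|^2<\eps^2/8$.

So all but $2\eps n$ light vertices have $\|N_u\|^2\ge\eps^2/8$. For them, Lemma~\ref{lem:flat} gives $\|Y^2_u\|^2\ge\eps^2/(16L^2)\ge\eps^5$. The vertices that are not light have $\|Y^1_u\|^2\ge\eps^5$.
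\end{proof}

\subsection{Degrees as independent colors}

\begin{proof}[Proof of Proposition~\ref{prop:labels}]
For $u=1,\dots,n$ in turn, reveal the pairs of $Z$ joining $u$ to later vertices. This determines $\deg_G(u)$. Suppose that $u\le(1-\tau)n$. Given the past, $\deg_G(u)$ is a constant plus at least $\tau n$ independent $\mathrm{Bern}(p)$ variables with fixed signs. For $0<|j|\le h/2$, the $j$th Fourier coefficient of its law modulo $h$ has modulus at most
\[
\exp\big(-\tau np(1-p)(1-\cos(2\pi j/h))\big)\le\exp(-4\tau npj^2/h^2)\le\exp(-4j^2/\tau).
\]
This law is therefore within total variation distance $\sum_{j\ge1}e^{-4j^2/\tau}\le\tau$ of the uniform law. Using a maximal coupling, choose $\theta_u$ to be uniform given the past and congruent to $\deg_G(u)$ with conditional probability at least $1-\tau$. For the remaining vertices, choose $\theta_u$ afresh. The variables $\theta_u$ are independent and uniform. The number of disagreements is stochastically dominated by $\lceil\tau n\rceil+\mathrm{Bin}(n,\tau)$, which is at most $3\tau n$ with high probability.
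\end{proof}

\subsection{Paving a tensor product}

Let $D:=n^2$, $m:=\lceil2\log n\rceil$, and $\delta:=\log^{-3}n$. Note that $D\le e^m$ and $\delta=O(m^{-3})$. The next lemma is a block version of the random paving theorem, and its proof follows the scheme of~\cite{BT,TroppPaving}.

\begin{lemma}\label{lem:block}
Let $T$ be a matrix with at most $D$ rows and at most $D$ columns, partitioned into blocks $T_{ab}$. Suppose that $\|T\|\le1$ and $\|T_{ab}\|\le\delta$ for all $a,b$. Let $R$ and $R'$ be the coordinate projections obtained by keeping each block of rows, respectively columns, independently with probability $s$. Then
\[
\big(\E\|RTR'\|^{2m}\big)^{1/m}=O(s^{1/4}+1/m).
\]
\end{lemma}

\begin{proof}
Define $F(s):=\E\tr(RTR'T^{\top}R)^m$, so that $\E\|RTR'\|^{2m}\le F(s)\le D\,\E\|RTR'\|^{2m}$. Each term in the expansion of the trace involves at most $2m$ selectors. Hence $F(s)=\sum_{i=0}^{2m}c_is^i$ is a polynomial, and $0\le F\le D$ on $[0,1]$.

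Suppose first that $s\le m^{-4}$. Let $T_b$ be the $b$th block column. Apply Lemma~\ref{lem:chernoff} with $x=m^2$ to $T_b^{\top}RT_b$, which is a random subsum of the matrices $T_{ab}^{\top}T_{ab}$. Outside an event of probability $D^2e^{-m^2}$, every $b$ satisfies $\|RT_b\|^2\le2s+\delta^2m^2=O(m^{-4})$. Condition on such an $R$, and apply the lemma again to $RTR'T^{\top}R$, a random subsum of the matrices $RT_bT_b^{\top}R$. Outside a further event of probability $De^{-m^2}$, we get $\|RTR'\|^2=O(m^{-2})$. The two failure probabilities sum to less than $m^{-2m}$. Therefore, for an absolute constant $C_1$,
\begin{equation}\label{eq:small}
F(s)\le D(C_1m^{-2})^m\qquad\text{for }0\le s\le m^{-4}.
\end{equation}

A polynomial of degree at most $2m$ that is bounded by $B$ on $[0,1]$ has all coefficients bounded by $121^mB$. Indeed, Lagrange interpolation at the points $i/(2m)$ bounds it by $(4e)^{2m}B$ on the complex unit disk, and Cauchy's estimate applies. Applying this to $F(s)$, and to $F(m^{-4}s)$ using~\eqref{eq:small}, gives
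\[
|c_i|\le121^mD\min\big\{1,\ (C_1m^{-2})^mm^{4i}\big\}.
\]
Use the second bound for $i\le m/4$ and the first for $i>m/4$. For every $s\in[0,1]$, we obtain
\[
F(s)\le(2m+1)\,121^mD\max\big\{(C_1/m)^m,\ s^{m/4}\big\}.
\]
Taking $m$th roots completes the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:paving}]
Let $T=Y\otimes Y$. Let $P^\alpha$ be the coordinate projection onto the pairs $(u,v)$ with $u\ne v$ and $\alpha_u=\alpha_v$. Define $P^\beta$ in the same way, and let $P^{\cD}$ be the projection onto $\cD$. The norm to be estimated is at most $\|P^\alpha TP^\beta\|+\|P^\alpha TP^{\cD}\|$.

We first compare $P^\alpha$ with an independent selection of blocks. Let $\zeta_{u,i}$, for $u\in[n]$ and $i\in[K]$, be independent $\mathrm{Bern}(1/K)$ variables. Generate $\alpha_u$ as a uniform element of $\{i:\zeta_{u,i}=1\}$, or of $[K]$ if this set is empty. Then $\alpha$ is a uniform coloring. By symmetry, $\P(\zeta_{u,\alpha_u}=1\mid\alpha)=1-(1-1/K)^K\ge1/2$.

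Independently, choose a uniform partition $[n]=V_1\cup V_2$. For $u\in V_1$ and $i\in[K]$, let the block $(u,i)$ consist of the pairs $(u,v)$ with $v\in V_2$ and $\alpha_v=i$. Let $R$ project onto the blocks with $\zeta_{u,i}=1$. Given $\alpha$, each coordinate of $P^\alpha$ is selected with probability at least $1/8$. Thus $P^\alpha\preceq8\,\E[R\mid\alpha]$, and for every fixed matrix $X$,
\[
\|P^\alpha X\|^2=\|X^{\top}P^\alpha X\|\le8\,\E\big[\|RX\|^2\,\big|\,\alpha\big].
\]
Construct $R'$ from $\beta$ in the same way, independently. By Jensen's inequality,
\[
\E\|P^\alpha TP^\beta\|^{2m}\le64^m\,\E\|RTR'\|^{2m},\qquad
\E\|P^\alpha TP^{\cD}\|^{2m}\le8^m\,\E\|RTP^{\cD}\|^{2m}.
\]

Condition on the two partitions and on the colors in their second parts. The blocks are now fixed, and they are selected independently with probability $1/K$. The block of $T$ indexed by $(u,i)$ and $(w,j)$ is $Y_{uw}$ times a submatrix of $Y$, so its norm is at most $\delta$. Lemma~\ref{lem:block} gives $(\E\|RTR'\|^{2m})^{1/m}=O(K^{-1/4})$.

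Apart from zero columns, the block row $(u,i)$ of $TP^{\cD}$ is a submatrix of $Y\operatorname{diag}(Y_u)$, so its norm is also at most $\delta$. By Lemma~\ref{lem:chernoff}, $\|RTP^{\cD}\|^2\le2/K+\delta^2m^2$ outside an event of probability $De^{-m^2}$. Hence $(\E\|RTP^{\cD}\|^{2m})^{1/m}=O(1/K)$.

By Markov's inequality, each of $\|P^\alpha TP^\beta\|^2$ and $\|P^\alpha TP^{\cD}\|^2$ exceeds $e$ times its $L^m$ norm with probability at most $e^{-m}\le n^{-2}$. This proves the proposition.
\end{proof}

\section{Exact recovery: Proof of Theorem~\ref{thm:exact}}\label{sec:exact}

Let $A$ and $B$ be the adjacency matrices of $G$ and $H$, and let $d=np\ge(1+\xi)\log n$. For $u\ne v$, define
\[
\cS_{uv}:=\{w\notin\{u,v\}:A_{uw}\ne A_{vw}\}.
\]

\begin{lemma}\label{lem:separate}
There is a constant $c=c(\xi)>0$ such that, with high probability, the following holds for all $u\ne v$. Either $|\cS_{uv}|\ge cn$, or $\cS_{uv}$ contains at least $cd$ neighbors of $u$ in $Z$.
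\end{lemma}

\begin{proof}
Let $a>0$ be a small constant. Let $I$ be the set of $w\notin\{u,v\}$ that are adjacent in $G_0$ to exactly one of $u$ and $v$. The events $\{w\in\cS_{uv}\}$ are independent. They have probability at least $1/2$ for $w\in I$, and at least $p$ for every $w\notin\{u,v\}$. So if $|I|\ge an$ or $p\ge a$, then $|\cS_{uv}|\ge an/3$ with probability $1-e^{-\Omega(n)}$.

Otherwise, count the $w\notin\{u,v\}$ such that $uw\in Z$ and either $w\in I$ or $vw\in Z$. This is a sum of independent indicators with mean at most $2ad$. It reaches $a_0d/2$ with probability at most $(4ea/a_0)^{a_0d/2}$, which is at most $n^{-3}$ if $a$ is small enough. All other neighbors of $u$ in $Z$, except possibly $v$, lie in $\cS_{uv}$. With high probability $Z$ has minimum degree at least $a_0d$, and a union bound over $u,v$ completes the proof.
\end{proof}

Let $\hat\pi$ be the output of the algorithm of Section~\ref{sec:main}. The second stage finds a pseudo-permutation $M$ that minimizes $\cost(M):=\cE_M(A,B)$ subject to
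\begin{equation}\label{eq:near}
\sum_wM_{uv,w\hat\pi(w)}\ge(1-6\eps)n\,\mu_{uv}\qquad\text{for all }u,v,
\end{equation}
and then rounds it.

\begin{proof}[Proof of Theorem~\ref{thm:exact}, under~\eqref{eq:close}]
Assume the good event of Section~\ref{sec:main}, the conclusion of Lemma~\ref{lem:separate}, and the bound $\|Z-pJ\|=O(\sqrt d)$. Relabel $H$ so that $\pi$ is the identity. Then $\hat\pi$ moves at most $6\eps n$ vertices, so the identity satisfies~\eqref{eq:near}.

Write $M_{uv,wz}=\langle x_{uv},x_{wz}\rangle$, and define
\[
y_u:=\sum_{v\ne u}x_{uv},\qquad\Phi:=\sum_u\|y_u\|^2 .
\]
The vectors $x_{uv}$ with a common first index are orthogonal. Hence $\|y_u\|^2=1-\mu_{uu}$, and rounding makes at most $2\Phi$ errors. By~\eqref{eq:marginals}, we have $M_{uv,ww}=\mu_{uv}-\langle x_{uv},y_w\rangle$ and $0\le\langle x_{uv},y_w\rangle\le\mu_{uv}$. The terms of~\eqref{eq:near} with $\hat\pi(w)\ne w$ contribute at most $6\eps n\mu_{uv}$, and therefore
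\begin{equation}\label{eq:moved}
\sum_w\langle x_{uv},y_w\rangle\le12\eps n\,\mu_{uv}.
\end{equation}

\emph{Moving vertices is expensive.} We claim that for all $u\ne v$,
\begin{equation}\label{eq:local}
\sum_{w\in\cS_{uv}}M_{uv,ww}\ge cd\,\mu_{uv}-\sum_wZ_{uw}\langle x_{uv},y_w\rangle .
\end{equation}
If $|\cS_{uv}|\ge cn$, then by~\eqref{eq:moved} the left side is at least $(c-12\eps)n\mu_{uv}\ge cd\mu_{uv}$, since $d\le n/2$. Otherwise, restrict the sum to the neighbors of $u$ in $Z$ and apply Lemma~\ref{lem:separate}.

All terms of $\cE_M(A,A)$ are nonnegative, so it is at least the sum of the left side of~\eqref{eq:local} over $u\ne v$. Thus
\[
\cE_M(A,A)\ge cd\,\Phi-\sum_{u,w}Z_{uw}\langle y_u,y_w\rangle .
\]
Write $Z=pJ+(Z-pJ)$. By~\eqref{eq:moved}, the first part contributes at most $12\eps d\,\Phi$ to the last sum. The second contributes $O(\sqrt d)\,\Phi$, because the Gram matrix of the $y_u$ is positive semidefinite with trace $\Phi$. We conclude that
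\begin{equation}\label{eq:growth}
\cE_M(A,A)\ge\tfrac12cd\,\Phi .
\end{equation}

\emph{The edits cannot pay for it.} For an ordered pair $(v,z)$, let $\eta_{vz}:=\sum_{u,w}M_{uv,wz}(A_{uw}-A_{vz})^2$. The term with $(u,w)=(v,z)$ vanishes, so
\[
\eta_{vz}\le1-M_{vv,zz}=\|y_v\|^2+\langle x_{vv},y_z\rangle\le\|y_v\|^2+\|y_z\|^2 .
\]
The last step uses $M_{vv,zz'}\le\mu_{zz'}$. The pair $(v,z)$ contributes $1-\eta_{vz}$ to $\cost(M)$ if it is edited, and $\eta_{vz}$ otherwise. The cost of the identity is the number of edited ordered pairs. By the optimality of $M$,
\[
0\ge\cost(M)-\cost(\mathrm{id})=\cE_M(A,A)-2\sum_{(v,z)\text{ edited}}\eta_{vz}\ge\cE_M(A,A)-4\sum_v\kappa_v\|y_v\|^2 .
\]
Set $c_\xi:=c/16$. Using~\eqref{eq:growth} and $\|y_v\|^2\le1$, we obtain
\[
\tfrac12cd\,\Phi\le\tfrac14cd\,\Phi+4\sum_{v\,:\,\kappa_v>c_\xi d}\kappa_v .
\]
The number of errors is therefore at most $2\Phi\le\frac{32}{cd}\sum_{v:\kappa_v>c_\xi d}\kappa_v$. This proves Theorem~\ref{thm:exact}, and completes the proof of Theorem~\ref{thm:general}.
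\end{proof}

\end{document}
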